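\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\lG}{\widetilde{G}}
\newcommand{\lH}{\widetilde{H}}
\newcommand{\lK}{\widetilde{K}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tran}{Tran}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Cent}{Cent}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Global L-packets of inner forms of $GSp(2n)$ and $GSO(2n)$}
\author{Claude}
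\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F70 (primary); 11F72, 22E50 (secondary)}
\keywords{similitude group, inner form, L-packet, multiplicity formula, endoscopic transfer}

\begin{abstract}
We determine the discrete automorphic spectrum with generic parameters for every inner form of $GSp(2n)$ and $GSO(2n,\eta)$ over a number field. No local condition is imposed, and representations are not identified with their conjugates under the outer automorphism. This extends the theorems of B.~Xu on the quasisplit groups.
\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $F$ with ad\`ele ring $\A$. Take for $G$ one of the quasisplit groups $Sp(2n)$ and $SO(2n,\eta)$, and let $\lG$ be $GSp(2n)$ or $GSO(2n,\eta)$, with similitude character $\lambda$. In the orthogonal case the full orthogonal group provides an outer automorphism $\theta_0$, and we put $\Sigma_0=\la\theta_0\ra$. In the symplectic case $\Sigma_0=1$. The generic discrete parameters $\phi\in\bar\Phi_2(G)$ of Arthur \cite{Art13} are sums of distinct cuspidal representations of general linear groups, all of orthogonal type. For an inner form $\lG'$ of $\lG$ and a unitary central character $\zeta$, the discrete automorphic representations whose Satake parameters project to those of $\phi$ span a space
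\[
L^2_{disc,\phi}(\lG',\zeta).
\]
We always take $\zeta$ compatible with the central character attached to $\phi$.

Xu \cite[Theorem 1.1]{Xu25} decomposed this space into global $L$-packets when $\lG'=\lG$, after identifying each local representation with its $\theta_0$-conjugate. He also showed \cite[Theorem 1.2]{Xu25} that endoscopic transfer takes global packets to global packets, provided that one of the two factors of the parameter has no constituent of $GL$-type. We remove all three restrictions: on the group, on $\theta_0$, and on the parameter.

Let $Y$ be the group of automorphic characters of $\lG(\A)$ trivial on $G(\A)$ and on the scalars, and put $\Gamma=Y\times\Sigma_0$. The parameter $\phi$ determines a finite subgroup $\Gamma_\phi\subseteq\Gamma$ and a finite abelian group $\cS=\cS_{\tilde\phi}$ (see Section~\ref{sec:packets}). Our main result is the following.

\begin{theorem}\label{thm:A}
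For every $\phi\in\bar\Phi_2(G)$ there is a $\Gamma$-orbit $\cA(\phi)$ of packets $\Pi=\otimes'_v\Pi_v$ of $\lG(\A)$ with the following property. Let $\lG'$ be any inner form of $\lG$, and let $\Pi'=\otimes'_v\Pi'_v$ be the transfer of $\Pi$ to $\lG'$. When $\Pi'$ is not empty, the endoscopic character relations attach to it a number $d(\Pi)$, a subgroup $R(\Pi)\subseteq\cS$, and a character $\la\cdot,\pi\ra$ of $R(\Pi)$ for each $\pi\in\Pi'$. As representations of $\lG'(\A)$,
\begin{equation}\label{eq:main}
L^2_{disc,\phi}(\lG',\zeta)\cong\bigoplus_{\Pi\in\cA(\phi)}\ \bigoplus_{\substack{\pi\in\Pi'\\ \la\cdot,\pi\ra=1}}\frac{n_\phi\,d(\Pi)}{[\cS:R(\Pi)]}\;\pi,\qquad n_\phi=[\Stab_\Gamma(\Pi):\Gamma_\phi].
\end{equation}
If $\lG'=\lG$, then $d(\Pi)=1$ and $R(\Pi)=\cS$.
\end{theorem}

This is the multiplicity formula conjectured in \cite[\S12]{Kot84}. Since the Ramanujan conjecture is open, we follow Arthur in letting a nontempered local packet consist of standard modules; in \eqref{eq:main} these stand for their semisimplifications. We call the members of $\cA(\phi)$ \emph{automorphic packets}. Theorem~\ref{thm:A} rests on our second result.

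\begin{theorem}\label{thm:B}
Let $\phi\in\bar\Phi_2(G)$ be the image of a parameter $\phi_H$ of an elliptic endoscopic group $\lH$ of $\lG$. Then every packet in $\cA(\phi_H)$ transfers to a packet in $\cA(\phi)$. Moreover, for $\Pi\in\cA(\phi)$ the $\phi$-part of the stable trace formula is
\begin{equation}\label{eq:smf}
S^{\lG}_{\phi}=|\cS|^{-1}\sum_{\gamma\in\Gamma/\Gamma_\phi}\ \sum_{\pi\in\gamma\Pi}\tr\pi
\end{equation}
on all test functions, whether or not they are $\Sigma_0$-invariant.
\end{theorem}

The last clause is needed even for inner forms of $GSp(2n)$. At a quaternionic place, an outer automorphism of $\lH$ changes the sign of the transfer factor, so results modulo $\theta_0$ do not determine the endoscopic terms.

For $SO(2n)$ the local ambiguity was resolved by Arthur \cite[Theorem 8.4.1]{Art13}. Multiplicity formulas for certain inner forms of isometry groups are due to Ta\"ibi \cite{Tai} and to Chen and Zou \cite{CZ}. Inner forms of $GSp(4)$ were treated locally by Chan and Gan \cite{CG} and globally by R\"osner and Weissauer \cite{RW}. In general rank, Kret and Shin \cite{KS} studied cohomological representations with a Steinberg component, and Masuzawa \cite{Mas} transferred the discrete packets of $p$-adic $GSp(2n)$ to its inner form for $p>2$. Like \cite{Xu25}, we take as given the results of \cite{Art13} and the stabilized trace formulas, with the hypotheses on which they depend. We do not treat nongeneric parameters.

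The sections are arranged as follows. Sections~\ref{sec:packets} and~\ref{sec:stf} collect what we use from the literature, and Section~\ref{sec:statements} states the results in full. Section~\ref{sec:aux} constructs auxiliary global parameters. Section~\ref{sec:theta} uses them, in the manner of Arthur and Xu, to remove the outer automorphism. The trace formula then proves functoriality when the endoscopic element is nontrivial at some finite place. For the remaining cases, Section~\ref{sec:kernel} uses the kernel introduced by Ginzburg \cite{Gin} for isometry groups (see also \cite{Jia}). We identify the local components of the resulting lift by analytic continuation from the auxiliary parameters. Section~\ref{sec:proof} passes to inner forms.

\section{L-packets}\label{sec:packets}

Let $F$ be local or global, of characteristic zero. For induction we allow products
\[
G=G_1\times\dots\times G_q,\qquad \lG=\Big\{(g_i)\in\prod_i\lG_i:\lambda(g_1)=\dots=\lambda(g_q)\Big\}
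\]
of quasisplit symplectic and special even orthogonal groups, with $\Sigma_0$ the product over the factors. Levi subgroups and endoscopic groups of $\lG$ are products of general linear groups with a group of this kind. A split factor $SO(2)$ is counted as $GL(1)$. Central characters are characters of the scalars. We fix a $\Sigma_0$-stable Whittaker datum. For $q=1$ all Whittaker data of $\lG$ are conjugate.

Let $Y$ be the group of characters of $\lG(F)$, or of $\lG(\A)/\lG(F)$, that are trivial on the points of $G$ and on the scalars. They have the form $\omega\circ\lambda$ with $\omega^2=1$. Put $\Gamma=Y\times\Sigma_0$. An element $s$ of the centralizer of a parameter $\phi$ in $\widehat G\rtimes\Sigma_0$ has a class $\theta(s)\in\Sigma_0$ and defines a character $\alpha(s)\in Y$. For an involution, $\alpha(s)$ is given by the determinant of $\phi$ on the $(-1)$-eigenspace. The pairs $(\alpha(s),\theta(s))$ form the group $\Gamma_\phi$. The kernel of $\alpha$ on Arthur's group $\cS_\phi$ is $\cS=\cS_{\tilde\phi}$. We write $(H,\phi_H)\to(\phi,s)$ for the usual correspondence with endoscopic data, and $\Theta_\pi$ for the character of $\pi$.

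\subsection{Local theory}
Call $\phi$ \emph{almost tempered} if its exponents have absolute value less than $1/2$. Let $\Irr(\phi,\zeta)$ be the set of irreducible representations of $\lG(F)$ with central character $\zeta$ that lie above Arthur's packet for $\phi$. A \emph{section} is a set $\Pi$ of representatives for the $\Gamma$-orbits in $\Irr(\phi,\zeta)$. Arthur's pairing restricts to $\cS$, and we put
\[
\Theta_{\Pi,x}=\sum_{\pi\in\Pi}\la x,\pi\ra\Theta_\pi\quad(x\in\cS),\qquad\Theta_\Pi=\Theta_{\Pi,1}.
\]
The following facts are in \cite[\S6]{Xu16} and \cite[Proposition 3.11, \S4]{Xu18}; for genericity see \cite[\S8.3]{Art13} and \cite{Ato}.
\begin{enumerate}
\item[(L1)] Every $\pi\in\Irr(\phi,\zeta)$ has stabilizer $\Gamma_\phi$. The map $\pi\mapsto\la\cdot,\pi\ra$ embeds the set of $\Gamma$-orbits in $\widehat\cS$, and is onto if $F$ is $p$-adic. The generic $\pi$ are those with trivial character.
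\item[(L2)] Theorem~\ref{thm:local} below holds if representations are taken modulo $\Sigma_0$ and test functions are $\Sigma_0$-invariant. We call the resulting packets \emph{coarse}.
\item[(L3)] Coarse packets are compatible with parabolic induction, and the standard modules with almost tempered parameter are irreducible.
\end{enumerate}

\subsection{Global theory}
Let $\phi\in\bar\Phi_2(G)$. Its localizations are almost tempered, and $L^2_{disc,\phi}(\lG,\zeta)$ is cuspidal by \cite{JS}. We use the following results.
\begin{enumerate}
\item[(G1)] Formula \eqref{eq:qs} below holds modulo $\Sigma_0$ at every place, for a restricted product $\Pi$ of coarse packets \cite[Theorem 4.1]{Xu25}.
\item[(G2)] Two constituents of $L^2_{disc,\phi}(\lG,\zeta)$ with the same local characters $\la\cdot,\pi_v\ra$ are conjugate under $\Gamma$ \cite[Proposition 1.7]{Xu18}. For products this follows by restriction from $\prod\lG_i$. With (G1), it shows that a constituent $\pi$ has multiplicity $[\Stab_\Gamma(\pi):\Gamma_\phi]$.
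\item[(G3)] Some constituent is globally generic \cite{GRS}, \cite[Proposition 8.3.2]{Art13}. By (G2), every locally generic constituent is then isomorphic to a globally generic one.
\item[(G4)] A simple parameter is of \emph{$GL$-type} if at every place it has the form $\rho\oplus\rho^\vee$. If $q=1$ and one factor of $\phi_H$ has no constituent of $GL$-type, then the coarse packets in (G1) for $\phi_H$ transfer to those for $\phi$ \cite[Theorem 1.2]{Xu25}.
\end{enumerate}

\section{Stable trace formula}\label{sec:stf}

\subsection{Transfer}
Inner forms come with a fixed inner twisting, and are considered only for $q=1$. We write $\Tran$ and $\Tran'$ for the transfer of stable virtual characters from $\lH$ to $\lG$ and to $\lG'$. The first has the Whittaker normalization. Locally the second is normalized up to a constant of modulus one, and globally it is canonical. Transfer commutes with parabolic induction, with twisting by characters of $\lambda$, and with restriction from $\prod\lG_i$ to $\lG$.

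Let $\Gamma_H$ be the group $\Gamma$ for $\lH$. The reflection that induces $\theta_0$ on a factor of $\widehat H$ also acts on $\widehat G$. Hence for each $\gamma'\in\Gamma_H$ there is $\gamma\in\Gamma$ with $\Tran\circ\gamma'=\gamma\circ\Tran$.

If $q=1$, a proper elliptic $H$ is $G_1\times G_2$, where $G_1$ is of the same type as $G$ and $G_2$ is split orthogonal. We use the standard embedding of $L$-groups. The map $\Gamma_H\to\Gamma$ is then onto, and its kernel is generated by an automorphism $o$ of the endoscopic datum, which is $\theta_0$ on each orthogonal factor. It multiplies a lift of $s$ by the nontrivial element of $\ker(Spin\to SO)$. By \cite[\S3]{Art06} or \cite[\S5.3]{Kal}, locally
\begin{equation}\label{eq:sign}
\Tran'\circ\, o=\pm\Tran',
\end{equation}
with the minus sign exactly when $\lG'$ is quaternionic, that is, has nontrivial class in the Brauer group. Globally the sign is $+$.

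Let $F$ be $p$-adic. By \cite{Art93}, \cite{Art96} and \cite[I.4, XI]{MW16}, the space of tempered virtual characters of $\lG'$, or of $\lG$ for any $q$, is a direct sum
\begin{equation}\label{eq:dec}
\bigoplus_{(L,H)}\Ind_L\Tran'\,SD_{ell}(H).
\end{equation}
Here $(L,H)$ runs over classes of Levi subgroups with an elliptic endoscopic datum, and $SD_{ell}$ denotes stable elliptic virtual characters. Each summand is the space of coinvariants of $SD_{ell}(H)$ under the automorphisms of $(L,H)$. For different inner forms the actions of an automorphism differ by a scalar. For $\lG$, the stable virtual characters are the sum of the terms with $H=L$. Allowing nonunitary central characters on $L$ gives the same statements for all virtual characters. For the elliptic inner product on $L$, different $H$ are orthogonal, and
\begin{equation}\label{eq:ell}
\la\Tran'\Theta,\Tran'\Theta_1\ra_{ell}=c(L,H)\sum_{a\in{\rm Out}_L(H)}\la a\Theta,\Theta_1\ra_{ell},
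\end{equation}
with $c(L,H)>0$ independent of the inner form.

\subsection{The $\phi$-component}
Let $F$ be global and $\phi\in\bar\Phi_2(G)$. By \cite{BR}, \cite{Shi} and \cite{JS}, no proper Levi subgroup of $\lG'$ contributes to the $\phi$-part of the discrete trace formula. Arthur's stabilization \cite{Art03}, separated according to Satake parameters as in \cite[\S5]{Xu18}, therefore reads
\begin{equation}\label{eq:stf}
\tr L^2_{disc,\phi}(\lG',\zeta)=\sum_{s\in\cS}E'_s,\qquad E'_s=\sum_{(H,\phi_H)\to(\phi,s)}\iota(\lG,\lH)\Tran' S^{\lH}_{\phi_H}.
\end{equation}
For $\lG'=\lG$ we write $E_s$, so that $E_1=S^{\lG}_\phi$. Each $E_s$ is $\Gamma$-invariant. If $s\ne1$ and \eqref{eq:smf} holds for $\phi_H$ with a packet $\Pi_H$, then
\begin{equation}\label{eq:count}
E_s=|\cS|^{-1}\sum_{\gamma\in\Gamma/\Gamma_\phi}\gamma\Tran\Theta_{\Pi_H}.
\end{equation}
Indeed, the two sides are proportional by equivariance, and the constant is computed in the proof of \cite[Lemma 5.25]{Xu18}.

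\section{Statements of main results}\label{sec:statements}

We begin with the two local statements that give Theorem~\ref{thm:A} its meaning.

\begin{theorem}\label{thm:local}
Let $F$ be local and $\phi$ almost tempered. The sections $\Pi$ with $\Theta_\Pi$ stable, which we call \emph{packets}, form one $\Gamma$-orbit. Their characters span the stable combinations of members of $\Irr(\phi,\zeta)$. If $(H,\phi_H)\to(\phi,s)$ and $\Pi_H$ is a packet above $\phi_H$, then $\Tran\Theta_{\Pi_H}=\Theta_{\Pi,s}$ for a packet $\Pi$, denoted by $\Tran\Pi_H$.
\end{theorem}

\begin{theorem}\label{thm:localinner}
Let $F$ be local. The tempered dual of $\lG'$ is a disjoint union of finite, possibly empty sets $\Pi'$ indexed by the tempered packets $\Pi$ of $\lG$. Up to a constant of modulus one, $\Tran'\Theta_\Pi=d(\Pi)\sum_{\pi\in\Pi'}\Theta_\pi$ with $d(\Pi)>0$. If $\Tran\Pi_H=\Pi$, then $\Tran'\Theta_{\Pi_H}$ is either zero or a combination of the members of $\Pi'$ in which every coefficient has modulus $d(\Pi)$.
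\end{theorem}

For archimedean $F$ both theorems are due to Langlands and Shelstad (see \cite{She} and \cite[\S5.6]{Kal}). For almost tempered $\Pi$, the set $\Pi'$ consists of the standard modules induced from the corresponding packet of a Levi subgroup, and the same character relations hold.

\begin{theorem}\label{thm:qs}
Let $F$ be global, $q$ arbitrary and $\phi\in\bar\Phi_2(G)$. There is a restricted product $\Pi$ of local packets, unique up to $\Gamma$, such that
\begin{equation}\label{eq:qs}
L^2_{disc,\phi}(\lG,\zeta)\cong\bigoplus_{\gamma\in\Gamma/\Gamma_\phi}\ \bigoplus_{\pi\in\gamma\Pi,\ \la\cdot,\pi\ra=1}\pi .
\end{equation}
Theorem~\ref{thm:B} holds for $\lG$, with $\cA(\phi)=\Gamma\cdot\Pi$.
\end{theorem}

Now let $q=1$, $\Pi\in\cA(\phi)$ and $(H,\phi_H)\to(\phi,s)$. Define $\Theta'_{\Pi,s}$ as the average of $\Tran'\Theta_{\Pi_H}$ over the finitely many $\Pi_H\in\cA(\phi_H)$ with $\Tran\Pi_H=\Pi$. This involves no choices. Put $d(\Pi)=\prod_vd(\Pi_v)$.

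\begin{theorem}\label{thm:inner}
If $\Pi'\neq\emptyset$, then $R(\Pi)=\{s\in\cS:\Theta'_{\Pi,s}\ne0\}$ is a subgroup, and there are characters $\la\cdot,\pi\ra$ of it such that
\[
\Theta'_{\Pi,s}=d(\Pi)\sum_{\pi\in\Pi'}\la s,\pi\ra\Theta_\pi,\qquad s\in R(\Pi).
\]
With these definitions \eqref{eq:main} holds.
\end{theorem}

\section{Auxiliary parameters}\label{sec:aux}

Let $F$ be global and let $K=K_1\times\dots\times K_r$ be a product as in Section~\ref{sec:packets}, with discriminant characters $\eta_j$. A \emph{family} for $\lK_j$ at $v$ consists of the representations $I(\nu)=\Ind(\delta\otimes\nu)$. Here $\delta$ is a fixed generic discrete series of a Levi subgroup, and $\nu$ acts by $|\det|^{\nu_i}$ on its general linear factors, with $|{\rm Re}\,\nu_i|<1/2$. Each $I(\nu)$ has one generic constituent, and every generic representation with almost tempered parameter arises in this way. A family for $\lK$ is a tuple of families.

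We choose the following data.
\begin{itemize}
\item A finite set $S$ of places, containing those above $2\infty$ and those where $K$ ramifies.
\item A set $S_0\subseteq S$ of at least three finite places, among them $w_0$ and $w_1$. For $v\in S_0-\{w_0\}$, the center of $K(F_v)$ is compact and $\delta_v$ is a discrete series of $K(F_v)$, with $\delta_{w_1}$ the Steinberg representation.
\item A subset $U\subseteq S-S_0$, and a family at each $u\in U$.
\item A nonempty finite set $T$ of places outside $S$ at which $K$ splits, such that every quadratic character unramified outside $S$ and trivial at $T$ lies in $\la\eta_1,\dots,\eta_r\ra$.
\end{itemize}
Such a set $T$ exists by the Chebotarev density theorem.

\begin{lemma}\label{lem:glob}
There are cuspidal representations of the groups $\lK_j$, with simple generic parameters $\dot\phi_j$, such that:
\begin{enumerate}
\item the $\dot\phi_j$ are unramified outside $S$, and the restriction to $K(F_v)$ contains $\delta_v$ for $v\in S_0-\{w_0\}$;
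\item at each place of $T$ the Satake eigenvalues of all the $\dot\phi_j$ together are distinct and different from $\pm1$, apart from one eigenvalue $1$ for each symplectic factor;
\item at $u\in U$ the component is a twist of a constituent of some $I(\nu_u)$ by a character of $\lambda$.
\end{enumerate}
The closure of the set of $(\nu_u)_{u\in U}$ so obtained contains all imaginary points.
\end{lemma}

We call these representations \emph{auxiliary}.

\begin{proof}
We treat the factors successively. It suffices to work on $K_j$, since a cuspidal representation of $K_j$ occurs in the restriction of one of $\lK_j$.

Take an arbitrary test function $f_U$ at $U$, pseudo-coefficients at $S_0-\{w_0\}$, and the idempotent of a congruence subgroup at $w_0$. At $w_1$ use the Euler--Poincar\'e function, with the appropriate sign. At $v\in T$ take $h*h^*$, where $h\ne0$ is spherical and its Satake transform vanishes wherever (2) fails or two eigenvalues have ratio $q_v$. Elsewhere take nonzero functions of positive type, equal to the unit outside $S$.

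By \cite[Theorem 7.1]{Art88} and \cite[Theorem 2]{Kot88}, the geometric side of the trace formula involves only elliptic semisimple classes. If the level at $w_0$ is deep enough for the support of $f_U$, their characteristic polynomials leave only the identity. On the spectral side, the choice at $T$ leaves only generic multiplicity-free parameters, which contribute only through the cuspidal spectrum. The local components are tempered or fully induced, so the pseudo-coefficients select the $\delta_v$. The Steinberg component shows that the parameter is simple, unless $K_j$ is orthogonal and the parameter contains a quadratic character. Condition (2) excludes this. Thus
\[
f_U(1)=\sum_\pi c_\pi\tr\pi_U(f_U),
\]
where $\pi$ runs over representations satisfying (1) and (2), and the $c_\pi\ge0$ depend on the level but not on $f_U$.

For self-adjoint $f$ put $M=\sup_\pi\|\pi_U(f)\|$. The identity gives $f^{*2a}(1)\le M^{2a-2}f^{*2}(1)$ for all $a\ge1$, so $f$ has norm at most $M$ in the regular representation. Hence any constituent $\pi_\infty$ of the restriction of $I(\nu)$, with $\nu$ imaginary, is a Fell limit of representations $\pi_U$.

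We conclude as in \cite[Appendix A]{ILM}. Convergence bounds the $K$-types and the infinitesimal characters. After passing to a subsequence, the $\pi_U$ are therefore constituents of $\Ind(\delta_1\otimes\nu_a)$, with $\delta_1$ fixed and $\nu_a\to\nu'$. By \cite[Proposition 3.3]{MS} the real parts stay away from $\pm1/2$, so $\nu'$ is almost tempered. The limit $\pi_\infty$ is a constituent of $\Ind(\delta_1\otimes\nu')$ \cite{Mil}. By (L3) and the uniqueness of inducing data, $\delta_1\otimes\nu'$ is conjugate to a constituent of the restriction of $\delta\otimes\nu$. This gives (3) and the density.
\end{proof}

In the next two lemmas $\lK$ is an iterated endoscopic group of $\lG$, possibly $\lG$ itself. An auxiliary representation then gives $\dot\phi\in\bar\Phi_2(G)$, and $\Gamma_{\dot\phi}$ is the group $\Gamma_1$ generated by the $\eta_j\circ\lambda$.

\begin{lemma}\label{lem:iso}
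Let $\gamma\in\Gamma$. If $\gamma_v\in\Gamma_{\dot\phi_v}\Sigma_0$ for all $v\notin S$, and $\gamma_t\in\Gamma_{\dot\phi_t}$ for one $t\in T$, then $\gamma\in\Gamma_{\dot\phi}$.
\end{lemma}

\begin{proof}
The characters occurring in $\Gamma_{\dot\phi_v}$ are unramified for $v\notin S$, and $\Gamma_{\dot\phi_v}=1$ for $v\in T$. So $\gamma=(\omega\circ\lambda,1)$, with $\omega$ unramified outside $S$ and trivial at $T$.
\end{proof}

The next lemma carries information from auxiliary parameters to arbitrary ones. Fix a family at every place, unramified almost everywhere. For given $S_0$ and $U$, take $S$ to be the union of $S_0\cup U$ with a fixed large finite set.

\begin{lemma}\label{lem:prop}
For each $v$ and $\gamma\in\Gamma/\Gamma_1$, let $Z_v(\gamma)$ be a closed analytic set of parameters $\nu$ of the family at $v$. Call it \emph{full} if it contains every $\nu$. Assume the following.
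\begin{enumerate}
\item[(a)] For almost all $v$ at which $K$ splits, if $Z_v(\gamma)$ and $Z_v(\gamma')$ are full then $\gamma_v=\gamma'_v$.
\item[(b)] For each of two disjoint choices of $S_0$, there is a finite set $\Gamma^0\subseteq\Gamma$, independent of $U$, such that every auxiliary representation has $(\nu_u)\in\prod_{u\in U}Z_u(\gamma)$ for some $\gamma\in\Gamma^0$.
\end{enumerate}
Then there is one $\gamma$ for which all the $Z_v(\gamma)$ are full.
\end{lemma}

\begin{proof}
For fixed $S_0$ and $U$, the finitely many products in (b) cover the imaginary points, by Lemma~\ref{lem:glob}. One of them contains an open set of imaginary points, so its factors are full. Letting $U$ grow, we find one $\gamma$ that serves for all $v\notin S_0$. By (a) and the Chebotarev theorem, the elements found for the two choices of $S_0$ agree modulo $\Gamma_1$.
\end{proof}

In our applications there are at most two distinct nontrivial $\eta_j$. Infinitely many places are inert for both, so there are enough choices of $S_0$.

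\section{Removing the outer automorphism}\label{sec:theta}

\begin{proposition}\label{prop:qs}
Assume Theorem~\ref{thm:local} for groups of dimension at most $\dim G$. Let $\phi\in\bar\Phi_2(G)$.
\begin{enumerate}
\item For every $s\in\cS$ we have $E_s=\sum_\Pi w(\Pi,s)\Theta_{\Pi,s}$, where $\Pi$ runs over restricted products of packets above the $\phi_v$.
\item Formula \eqref{eq:qs} holds.
\item Suppose that $w(\Pi,t)\ge0$ for all $\Pi$ and all $t\neq1$, and that $s$ has nontrivial image in $\cS_{\tilde\phi_v}$ at some finite place. Then $w(\Pi,s)=0$ unless $\Pi\in\cA(\phi)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $s\ne1$, part (1) follows by induction. Then \eqref{eq:stf} shows that $E_1$ is a combination of representations with components in the sets $\Irr(\phi_v,\zeta_v)$. It is stable at each place, which gives (1) for $s=1$.

The multiplicity of $\pi\in\Pi$ is thus $m(\pi)=\sum_sw(\Pi,s)\la s,\pi\ra$. By (G1) it vanishes unless $\la\cdot,\pi\ra=1$, and in that case it equals the multiplicity of the generic member $\pi_0$. Now (G2) gives (2).

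For (3), choose $\pi\in\Pi$ with $\la s,\pi\ra=-1$. If $\Pi\notin\cA(\phi)$, then
\[
0=m(\pi_0)-m(\pi)=\sum_tw(\Pi,t)(1-\la t,\pi\ra),
\]
and every term is nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
We argue by induction on $\dim G$. We may assume that $F$ is $p$-adic and, by (L3) and \eqref{eq:dec}, that $\phi$ is bounded.

\emph{Step 1.} Suppose that $H$ is elliptic, possibly equal to $G$, and that $\phi_H$ is discrete. Choose a number field with places $u,u',w_1$ whose completions are $F$. Globalize $G$ and the endoscopic datum so that they localize to the given ones at these places. This only requires lifting a basis of the group of quadratic characters involved. Apply Lemma~\ref{lem:glob} to $K=H$, with $\delta_u=\delta_{u'}$ of parameter $\phi_H$. Let $\dot\cS$ be the group $\cS$ for the resulting $\dot\phi$. On each factor of $G$, the parameter $\dot\phi$ has at most two constituents, each multiplicity-free at $u$. Hence $\dot\cS$ embeds in $\cS$.

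Fix $t\in T$ and a locally generic constituent $\dot\pi$ of $L^2_{disc,\dot\phi}$. Call an adelic representation $\pi$ \emph{adapted} if $\pi_t=\dot\pi_t$, if $\pi_v\in\Sigma_0\dot\pi_v$ for $v\ne u,u'$, and if $\pi_{u'}$ lies in the coarse packet of $\dot\pi_{u'}$. Let $\chi,\chi'\in\widehat\cS$. If they agree on $\dot\cS$, then exactly one adapted constituent of $L^2_{disc,\dot\phi}$ has characters $\chi$ at $u$ and $\chi'$ at $u'$, and its multiplicity is one. Existence follows from (G1), after applying a global element of $\Sigma_0$ to adjust $\pi_t$. The rest follows from (G2) and Lemma~\ref{lem:iso}. If $\chi$ and $\chi'$ disagree on $\dot\cS$, there is no such constituent.

Let $D(\chi')$ be the sum of $\Theta_{\pi_u}$ over the adapted constituents with character $\chi'$ at $u'$. The corresponding coefficient in $E_x$ has the form $\chi'(x)D_x$, where $D_x$ is a virtual character of $\lG(F)$ independent of $\chi'$. For $x=1$ this follows from stability and (L2). For $x\ne1$ it follows from (L2) and Proposition~\ref{prop:qs}(1) for the endoscopic groups. So
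\[
D(\chi')=\sum_{x\in\dot\cS}\chi'(x)D_x
\]
depends only on $\chi'|_{\dot\cS}$. The $\pi_u$ therefore form a section $\Pi$, and $D_x=|\dot\cS|^{-1}\Theta_{\Pi,x}$. As $D_1$ is stable, $\Pi$ is a packet.

Suppose $H\neq G$. The parameter of $H$ has simple factors, so Proposition~\ref{prop:qs}(2) gives \eqref{eq:smf} for it, and \eqref{eq:count} applies. At $t$ the transfer is an irreducible principal series, by descent to a maximal torus. By Lemma~\ref{lem:iso}, a single coset $\gamma\Gamma_{\dot\phi}$ contributes to $D_s$. Hence some packet above $\phi_H$ transfers to a multiple of a translate of $\Theta_{\Pi,s}$, and the multiple is $1$ by (L2). Equivariance gives the same for every packet above $\phi_H$ and every central character.

\emph{Step 2.} In all other cases the pair $(H,\phi_H)$ descends to a proper Levi subgroup. By (L3), packets of that subgroup induce to packets. The induction hypothesis shows that $\Tran\Theta_{\Pi_H}$ is supported on such a packet, and (L2) determines the coefficients. Thus packets exist, and the character relation holds.

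\emph{Step 3.} For each $x\in\cS$ we now have a packet $\Pi_x$ such that $\Theta_{\Pi_x,x}$ is a transfer. For $x\neq1$, this character and its $\Gamma$-translates come from discrete packets in summands of \eqref{eq:dec} with $H\ne L$, since their coefficients are not all positive. The automorphisms of $(L,H)$ permute the linearly independent characters of these packets, up to scalars. So any pairwise nonproportional set of such transfers is linearly independent.

It follows that the $|\cS|\,[\Gamma:\Gamma_\phi]$ characters $\gamma\Theta_{\Pi_x,x}$ form a basis for the span of $\Irr(\phi,\zeta)$, and that those with $x=1$ span its stable part. In particular, every packet is a translate of $\Pi_1$.
\end{proof}

This basis also shows that the characters of the discrete packets span $SD_{ell}(\lG)$.

\section{An integral transform}\label{sec:kernel}

The aim of this section is the following case of functoriality.

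\begin{proposition}\label{prop:funct}
If $q=1$ and $G$ is orthogonal, then automorphic packets of $\lH$ whose parameter is discrete for $G$ transfer to automorphic packets.
\end{proposition}

We write $H=SO(k)\times SO(c,\eta)$, with $k=2n\ge4$ and $c=2m$. Let $\sigma$ and $\pi$ be globally generic cuspidal representations of $GSO(k)$ and $GSO(c,\eta)$, with disjoint parameters $\tau$ and $\phi_\pi$. By (G3) it is enough to transfer the packet that they define.

\subsection{Fourier coefficients}
Fix a nontrivial character $\psi$ of $\A/F$. A \emph{graded space} is a quadratic space $V=\bigoplus V^j$, graded by even integers with $V^j$ dual to $V^{-j}$, together with an element $f\in\mathfrak{so}(V)=\wedge^2V$ of degree $-2$. The part of $\wedge^2V$ of degree $\ge2$ is the Lie algebra of a unipotent group $N(V)$. This group has the character $\psi_f(\exp a\wedge b)=\psi((fa,b))$. We write $\ell_V$ for the corresponding Fourier coefficient, viewed as a linear form, and $I_V$ for the coinvariants of a $p$-adic representation $I$.

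Call $I$ \emph{$k$-small} if $I_V=0$ for every grading and every $f$ with $f^k\ne0$. In this subsection we allow $k=2$. For odd $b$, let $I(\chi;b)$ be the representation of the split group $SO(kb)$ induced from the character $\bigotimes_i\chi_i\circ\det$ of a Levi subgroup $GL(b)^n$, in either conjugacy class. For an isotropic subspace $Z$ of dimension $k$, let $\partial$ be the normalized Jacquet functor for its stabilizer $P_Z$, followed by Whittaker coinvariants for $GL(Z)$.

\begin{lemma}\label{lem:small}
$I(\chi;b)$ is $k$-small. For $b\ge3$ we have $\partial I(\chi;b)=I(\chi;b-2)$, and a scalar $t\in GL(Z)$ acts on it by $|t|^{-n(b-1)}$.
\end{lemma}

\begin{proof}
If $I(\chi;b)_V\ne0$, then $\psi_f$ is trivial on $N(V)\cap P$ for some conjugate $P$ of the inducing parabolic. So $f+f'$ lies in the nilradical of $P$ for some $f'$ of degree $\ge0$. As $P$ is the stabilizer of a flag with $k$ steps, $(f+f')^k=0$. The term of lowest degree is $f^k$.

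In the geometric lemma for $P_Z$, a term is generic on $GL(Z)$ only if each of the $2n$ ends of the blocks contributes exactly one character. These characters are $\chi_i^{\pm1}|\cdot|^{-(b-1)/2}$.
\end{proof}

We often meet the following situation. A linear form $\ell$ is equivariant for a character $\chi$ of a unipotent group $B$, a vector group $A$ normalizes $B$, and $a\mapsto\chi^a$ is a closed immersion. We call
\[
\vartheta\longmapsto\int_A\ell(a\vartheta)\,da
\]
an \emph{elementary integral} of $\ell$. Convolving $\vartheta$ with a function on $B$ multiplies $\ell(a\vartheta)$ by its Fourier transform at $\chi^a$, and differentiating along $B$ multiplies it by coordinates of $\chi^a$. So the local integrand has compact support at finite places and decreases rapidly at infinite places, uniformly in holomorphic families. For the same reason the integral is nonzero if $\ell$ is, and equals $\ell(\vartheta)$ for spherical $\vartheta$ at good places. Elementary integrals thus preserve Euler products.

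\begin{lemma}\label{lem:chain}
Let $V$ have degrees in $[-k,k]$ and a graded $f$-stable decomposition $V=Z\oplus V^\flat\oplus Z^*$. Suppose that $Z$ is isotropic, with basis $z_i=f^iz_0$ $(0\le i<k)$ and $\deg z_0=k$.
\begin{enumerate}
\item On a space of automorphic forms that is $k$-small at one place, $\ell_V$ is obtained by successive elementary integrals from the following form: take the constant term along $P_Z$, then the Whittaker coefficient on $GL(Z)$, then $\ell_{V^\flat}$.
\item If $I$ is $k$-small, then $I_V\cong(\partial I)_{V^\flat}$, equivariantly for the automorphisms of the graded space in $SO(V)$ that fix $z_0$. A scalar $t\in GL(Z)$ acts on $I_V\otimes\delta_{N(V)}^{-1/2}$ by $|t|^{a/2}$ times its action on $\partial I$, where $a=\dim V^\flat-\dim (V^\flat)^k+k-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B_i$ be the unipotent radical of the stabilizer of the flag given by $z_0,\dots,z_i$. Let $V_i$ be the orthogonal complement of these vectors and their duals. A vector $y\in V_i$ defines a character $\chi_y$ of $B_i$ through the chain $z_0\to\dots\to z_i\to y$. Let $\ell_i$ be the coefficient along $B_i$, for $\chi_{z_{i+1}}$, and along the stabilizer of $z_{i+1}$ in $N(V_i)$. Here $z_k=0$. Then $\ell_{-1}=\ell_V$, and $\ell_{k-1}$ is the form described in (1).

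The group defining $\ell_{i-1}$ is $B_{i-1}\cdot\exp(z_i\wedge V_i^{\ge2i+2-k})\cdot N(V_i)$. Expanding along all of $z_i\wedge V_i$ gives a sum over
\[
y\in z_{i+1}+V_i^{\ge k-2i}.
\]
Only isotropic $y$ contribute. Indeed, if $2i+2<k$ then $y$ has positive degrees. Otherwise an anisotropic $y$ gives a Jordan block of size $2i+3>k$, which smallness excludes. For $i<k-1$ the subgroup $A_i=\exp(z_{i+1}^*\wedge V_{i+1}^{\ge k-2i})$ of $N(V_i)$ acts simply transitively on the isotropic $y$. So the sum unfolds to an elementary integral of $\ell_i$ over $A_i$. For $i=k-1$, a nonzero $y$ gives a chain of length $k+1$, so only $y=0$ remains. This proves (1).

Locally, Fourier expansion is replaced by localization over the characters $\chi_y$. The same argument gives the isomorphism in (2). Each step depends only on the $z_i$, the grading and $f$, whence the equivariance. The $A_i$ make up the part of $N(V)$ of negative weight for $t$, which is dual to the part of degree $\le-2$ of the nilradical of $P_Z$. The modulus characters therefore leave the square root of the modulus of the degree zero part of that nilradical. This part has dimension $\dim V^\flat-\dim(V^\flat)^k$ in $Z\wedge V^\flat$ and dimension $n-1$ in $\wedge^2Z$.
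\end{proof}

\subsection{The kernel}
For odd $j$, let $J_j$ be the graded space of dimension $j$ with degrees $j-1,j-3,\dots,1-j$, on which $f$ has one Jordan block, and whose part of degree zero represents $1$. Let $v_1,\dots,v_{k-1}$ be a Jordan basis of $J_{k-1}$, so that $\deg v_i=k-2i$. Let $\mathbb H$ be the hyperbolic plane, and let $\Delta\in F^\times$ define $\eta$. Put
\[
W=\la-1,\Delta\ra\oplus\mathbb H^{m-1},\qquad W'=\la1,-\Delta\ra\oplus\mathbb H^{m+n-1},\qquad V=(W\otimes J_{k-1})\oplus W',
\]
with $W'$ in degree zero and killed by $f$. Then $V$ is split of dimension $k(c+1)$, and $\lG=GSO(W')$. Pairs $(g,h)\in GSO(W)\times GSO(W')$ with $\lambda(g)=\lambda(h)$ act on $V$, preserving the grading and $f$.

\begin{lemma}\label{lem:res}
There is a space $\cE$ of automorphic forms on $GSO(V)$, with the central character of $\sigma$, that is a quotient of
\[
\tau|\cdot|^m\times\dots\times\tau|\cdot|\rtimes\sigma
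\]
twisted by a power of $|\lambda|$, and has the following properties.
\begin{enumerate}
\item If $\tau_v=\bigoplus_i\chi_i^{\pm1}$ is unramified, then the restriction of $\cE$ to $SO(V)(F_v)$ is a sum of subquotients of $I(\chi;c+1)$.
\item The Whittaker coefficient $\Lambda$ of the constant term along $GL(k)^m\times GSO(k)$ is a nonzero Euler product. Up to scalars, its factor $\Lambda_v$ is the long intertwining operator followed by the Whittaker functional of the Levi subgroup.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\tau=\boxplus_i\tau_i$. Consider the Eisenstein series with cuspidal datum $\bigotimes_{i,j}\tau_i|\cdot|^{s_{ij}}\otimes\sigma$ near the point $s_{ij}=j$, where $1\le j\le m$. For roots positive at this point, the local intertwining integrals converge, because all local exponents are less than $1/2$. For roots vanishing there, the global operators are unitary. By the location of the poles of Rankin--Selberg $L$-functions \cite{JS}, the singular hyperplanes through the point are $s_{i1}=1$ and $s_{i,j+1}-s_{ij}=1$, and they are simple. Their roots form a basis, of which the point is a strictly positive combination.

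Let $\cE$ be the space of iterated residues. Only Weyl elements that make this basis negative survive in the constant terms. So $\cE$ is square-integrable \cite[I.4.11]{MW95}, hence semisimple. At an unramified place the induced representation is, up to twist, generated by its spherical vector. Thus $\cE$ is isotypic for the spherical constituent, whose Satake parameter gives (1).

The constant term in (2) is a sum of Eisenstein series on the Levi subgroup, indexed by reduced Weyl elements $w$. Their parameters are dominant, so taking Whittaker coefficients introduces no new poles. Hence $w$ again makes the basis negative. Being reduced, it then puts at most one copy of each $\tau_i$ in each $GL(k)$, and so exactly one. Therefore $w$ is the long element. Its term is a convergent nonzero local operator at each place, times a nonzero residue of $L$-functions.
\end{proof}

For $\vartheta\in\cE$, $\beta\in\pi$ and $h\in\lG(\A)$, choose $g_h\in GSO(W)(\A)$ with $\lambda(g_h)=\lambda(h)$. Define the \emph{lift}
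\[
\Phi(h)=\int_{SO(W)(F)\backslash SO(W)(\A)}\ell_V\big((gg_h,h)\vartheta\big)\,\beta(gg_h)\,dg .
\]
The two groups have the same similitude factors, both over $F$ and over $\A$. So $\Phi$ is a well-defined function of uniform moderate growth on $\lG(F)\backslash\lG(\A)$. Its central character $\zeta$ is the product of those of $\sigma$ and $\pi$.

\begin{lemma}\label{lem:cusp}
The lifts lie in $L^2_{disc,\tau\boxplus\phi_\pi}(\lG,\zeta)$.
\end{lemma}

\begin{proof}
We first work at an unramified place. We claim that, after localization at the infinitesimal character of $\pi_v^\vee$ for $SO(W)$,
\begin{equation}\label{eq:unr}
I(\chi;c+1)_V\cong\chi_1\times\dots\times\chi_n\rtimes C_c^\infty(SO(W))
\end{equation}
as representations of $SO(W)\times SO(W')$. We use induction on $n\ge1$.

For $n=1$, Kudla's filtration \cite{Kud} has pieces indexed by the dimension $e$ of an isotropic subspace $E\subseteq W$. The piece with $e=0$ is the right side of \eqref{eq:unr}. For $e>0$ the piece is induced from the stabilizer $P_E$, with $GL(E)$ acting by $\chi_1|\det|^{(e+1)/2}$. Its cuspidal support contains $\chi_1|\cdot|^e$, whose exponent exceeds $1/2$. So it vanishes after localization.

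For $n\ge2$, regard $I(\chi;c+1)$ as induced from $(\chi_1\circ\det)\otimes I'$ on the stabilizer of an isotropic subspace $D$ of dimension $c+1$. Here $I'$ is $(k-2)$-small. By the geometric lemma, the coinvariants are supported on the graded subspaces $D$ such that $fD=0$ and $f^{k-2}=0$ on $D^\perp/D$. These are
\[
D=(E^\perp\otimes v_{k-1})\oplus D',
\]
with $E\subseteq W$ and $D'\subseteq W'$ isotropic of dimensions $e$ and $e+1$. The corresponding piece is the normalized induction from $P_E\times P_{D'}$ of
\[
\chi_1|{\det}_E|^{e+1}\otimes\chi_1|{\det}_{D'}|^{e/2}\otimes\big(I'_{D^\perp/D}\otimes\delta_{N(D^\perp/D)}^{-1/2}\big).
\]
The two exponents are $\frac12\big(c-(c-e-1)+(e+1)\big)$ and $\frac12\big(c-(c-e)\big)$. They come from the stabilizer of $D$ in the degree zero Levi subgroup, from $P_E\times P_{D'}$, and from $N(V)\cap GL(D)$.

For $e=0$ we have $D^\perp/D=(W\otimes J_{k-3})\oplus (D'^\perp\cap W')/D'$, and the induction hypothesis applies. For $e>0$, apply Lemma~\ref{lem:chain}(2), with $k-2$ in place of $k$, to $z_0=\xi\otimes v_1$ for each nonzero $\xi\in E$. It shows that the elements of $P_E$ in the unipotent radical of the stabilizer of $\xi$ act trivially on the third factor. These generate $SL(E)$ and the unipotent radical of $P_E$. Here $a=(k-2)c-e-1$, so by Lemma~\ref{lem:small} the group $GL(E)$ acts on the third factor by $|\det|^{-(e+1)/2}$. The piece therefore vanishes after localization, as for $n=1$. This proves \eqref{eq:unr}.

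Coinvariants and localization are exact. So \eqref{eq:unr} and Lemma~\ref{lem:res}(1) show that, on $SO(W')(\A)$, every lift is a Hecke eigenfunction with the Satake parameters of $\tau\boxplus\phi_\pi$ at almost all places.

Suppose that a lift is not cuspidal. Take a parabolic subgroup $MN$ minimal among those with nonzero constant term. Pairing that constant term with a suitable cuspidal eigenform on $M(\A)^1$ gives a nonzero smooth function on $\mathfrak a_M$. The spherical Hecke algebra of $M(F_v)$ is finite over that of $SO(W')(F_v)$. Using two places of different residual characteristic, we see that the translates of this function by a dense subgroup span a finite-dimensional space. So it is an exponential polynomial, and a twist of a cuspidal representation of $M$ has the Satake parameters of $\tau\boxplus\phi_\pi$. This contradicts \cite{JS}, because $\tau\boxplus\phi_\pi$ is a sum of distinct self-dual constituents.
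\end{proof}

\subsection{The Whittaker coefficient}

\begin{lemma}\label{lem:whit}
The Whittaker coefficient of $\Phi$ at $h$ is a nonzero Euler product
\[
\prod_v\mathcal L_v\big((g_h,h)\vartheta_v\otimes g_h\beta_v\big).
\]
Up to a scalar, $\mathcal L_v$ depends only on $\sigma_v$ and $\pi_v$, and it varies holomorphically when they vary in families. Outside a fixed finite set of places it is nonzero on spherical data.
\end{lemma}

\begin{proof}
Write $W'=J_{c+k-1}\oplus\la-\Delta\ra$. Then $N(W')$ is maximal unipotent and its character is generic. Give $V$ the resulting total grading, and let $f$ be the sum of the two nilpotent elements. Put $\fm(j,\mu)=(W\otimes v_j)\wedge W'^{\mu}$, of degree $k-2j+\mu$. We must integrate $\vartheta$ against $\psi_f$ over $N(W\otimes J_{k-1})$, over $N(W')$, and over all $\fm(j,\mu)$ with $j<n$.

\emph{Step 1: exchange of roots} (compare \cite[\S7.1]{GRS}). For $i=n-1,\dots,1$, and for each $i$ for even $\mu$ decreasing from $c+k-2$ to $k-2i$, replace $\fm(i,-\mu)$ by $\fm(k-1-i,\mu)$.

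To justify a replacement, note that $[\fm(j,\mu),\fm(j',\mu')]$ has a component in $\wedge^2(W\otimes J_{k-1})$ only if $\mu+\mu'=0$, and in $\wedge^2W'$ only if $j+j'=k$. Also $N(W\otimes J_{k-1})$ lowers $j$, and $N(W')$ raises $\mu$. Hence, in the Lie algebra containing both exchanged summands, every bracket lies in the sum of the other summands. The character $\psi_f$ kills all brackets except those between the two exchanged summands, which it pairs perfectly. Fourier expansion along the new summand thus writes the old coefficient as an elementary integral of the new one.

These steps commute with $SO(W)$, so they apply to the period against $\beta$. At the end we have the $\fm(j,\mu)$ of degree $\ge2$ with $j\le k-2$.

\emph{Step 2: unfolding.} Let $X=W'^{\ge k}$, with Jordan basis $x_1,\dots,x_m$ in order of decreasing degree. Let $N_X$ be the upper triangular unipotent subgroup of $GL(X)$. With $W^+=W\oplus\la1\ra$ we have
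\[
V=X\oplus(W^+\otimes J_{k-1})\oplus\la-\Delta\ra\oplus X^*.
\]
Regrade $V$ by giving all of $X$ degree $k$. The group reached in Step 1 is then the product of $N_X$ with $N(V)$, except that $X\wedge(W\otimes v_{k-1})$ is missing.

Expand along this missing part. We get a sum of coefficients $\ell_\xi$ of $N(V)$ over $\xi\in{\rm Hom}(X,W)$. The nilpotent element for $\ell_\xi$ sends $x\in X$ to $\xi^+(x)\otimes v_1$. Here $\xi^+(x)\in W^+$ has components $\xi(x)$ and the $x_m$-coordinate of $x$. Its $k$-th power $X\to X^*$ is, up to sign, the Gram matrix of $\xi^+$. By smallness, $\xi^+(X)$ must be isotropic.

Suppose that $\xi^+$ is not injective. Let $j$ be the last index such that $\xi^+(x_j)$ depends linearly on its predecessors. Then $j<m$, and after translating by $N_X(F)$ we may assume $\xi^+(x_j)=0$. The transvections of $X$ in the direction $x_j$ fix $\xi$. Integrate over those in $N_X$ and expand along the others. This gives coefficients for the grading with $\deg x_j=k+2$, in which $x_j$ is sent to some $y\in x_{j+1}+\la x_1,\dots,x_{j-1}\ra$. By the choice of $j$ we have $\xi^+(y)\ne0$. So $x_j$ begins a chain of length at least $k+1$, and these coefficients vanish.

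The remaining $\xi$ form one orbit under $SO(W)(F)$, by Witt's theorem. Let $\xi_0$ be a representative, with stabilizer $G_0$. Let $N\subseteq SO(W)$ be the maximal unipotent subgroup attached to the isotropic flag given by $\xi_0(x_1),\dots,\xi_0(x_{m-1})$. The equation $u\xi_0=\xi_0\,n(u)$ defines a surjection $n:N\to N_X$ with kernel $G_0$. It pulls back $\psi_f$ to a generic character of $N$, and its graph is the stabilizer of $\xi_0$ in $SO(W)\times N_X$.

Apply Lemmas~\ref{lem:small} and~\ref{lem:chain} to the $m$ chains beginning at $x_1,\dots,x_m$. They show that $\ell_{\xi_0}$ is obtained from $\Lambda$ by elementary integrals. They also show that, at an unramified place $v$, the corresponding coinvariants of $I(\chi;c+1)$ have dimension one. The parabolic subgroup of $SO(W^+)$ stabilizing $\xi_0^+(X)$ acts on them through its graph in $SO(W^+)\times GL(X)$, and its unipotent elements must act trivially. Since $N(F)N(F_v)$ is dense in $N(\A)$, the form $\ell_{\xi_0}$ is invariant under the adelic points of the graph of $n$. The period therefore unfolds to
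\begin{equation}\label{eq:unfold}
\int_{G_0(\A)\backslash SO(W)(\A)}{\rm wh}(g\beta)\,\ell_{\xi_0}(g\vartheta)\,dg,
\end{equation}
where ${\rm wh}$ is a Whittaker coefficient of $\pi$. The unfolding converges absolutely because $\beta$ is cuspidal.

\emph{Step 3: local factors.} Write $g=ua\kappa$ in the Iwasawa decomposition. As for elementary integrals, the local integrand of \eqref{eq:unfold} decreases rapidly in $g^{-1}\xi_0$ and in the values of the simple roots on $a$. These quantities bound $g$ polynomially modulo $G_0$. Indeed, $g^{-1}\xi_0(x_j)$ bounds $a_j^{-1}$ for $j<m$, and $g^{-1}\xi_0(x_m)$ bounds the $SO(2)$-component of $a$. The roots then bound the $a_j$, and $g^{-1}\xi_0$ bounds $n(u)$.

So the local integrals converge, uniformly in families. At good places the spherical integrand is supported on $G_0$ times the maximal compact subgroup, and its value there is nonzero by the formulas of Gindikin--Karpelevich and Casselman--Shalika. At any place, convolution along $X\wedge(W\otimes v_{k-1})$ concentrates the integrand near $G_0$, so the integral is not identically zero. With Step 1, this defines nonzero forms $\mathcal L_v$.

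In a family, $\Lambda_v$ is holomorphic, being a convergent intertwining integral followed by a Jacquet integral. Each form in the construction has the equivariance needed for the next step at the points $\nu$ coming from auxiliary representations, because there it is a local factor of a global coefficient. By Lemma~\ref{lem:glob} it has this equivariance for all $\nu$. So each successive integral, and finally $\mathcal L_v$, is holomorphic.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:funct}}
Take the families through $(\sigma_v,\pi_v)$. For a parameter $\nu$, let $\cW_v(\nu)\neq0$ be the space of Whittaker functions on $\lG(F_v)$ produced by $\mathcal L_v$. Transfer commutes with induction, so there is a holomorphic family $I_v^+(\nu)$ of induced representations whose generic constituent lies in the transferred packet.

Let $e$ be the idempotent of a finite set of $K$-types, and let $h$ lie in the corner $e\mathcal He$ of the Hecke algebra of $\lG(F_v)$. Let $p_{h,\nu}$ be the characteristic polynomial of $h$ on $e\cdot\gamma_vI^+_v(\nu)$. Define $Z_v(\gamma)$ by the condition that $p_{h,\nu}(h)$ kills $e\cW_v(\nu)$ for all $e$ and $h$. By Lemma~\ref{lem:whit} this is a closed analytic set. By the Jacobson density theorem, if $\nu\in Z_v(\gamma)$ then every irreducible submodule of $\cW_v(\nu)$ is a constituent of $\gamma_vI^+_v(\nu)$. Likewise, if $\nu\in Z_v(\gamma)\cap Z_v(\gamma')$ then the two translates of $I_v^+(\nu)$ share a constituent. Taking $\nu$ in general position gives hypothesis (a) of Lemma~\ref{lem:prop}.

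For hypothesis (b), take an auxiliary pair, which we may assume globally generic by (G3). Its group $\cS$ has order two and injects into the local group at $w_1$. By \eqref{eq:count} and Proposition~\ref{prop:qs}(3), its transfer $\dot\Pi$ is automorphic. By Lemma~\ref{lem:cusp}, $\bigotimes_v\cW_v$ is then a direct sum of Whittaker models of the generic members of certain packets $\gamma\dot\Pi$.

Outside a finite set independent of $U$, we may use data that are spherical up to twist. Thus one summand has $\gamma$ unramified outside that set, which confines $\gamma$ to a finite set $\Gamma^0$. If $\bigotimes_{u\in U}\cW_u$ had another constituent, we would get a second summand agreeing with the first outside $U$. Lemma~\ref{lem:iso} excludes this. Twisting $\sigma_u$ or $\pi_u$ by a character of $\lambda$ twists $\cW_u$ and $I_u^+$ alike, so (b) holds.

Lemma~\ref{lem:prop} now gives $\gamma$ such that all the $Z_v(\gamma)$ are full. Return to the original pair. By Lemmas~\ref{lem:cusp} and~\ref{lem:whit}, its lift contains a generic cuspidal representation whose local components embed in the $\cW_v$. This representation is the generic member of $\gamma$ applied to the transferred packet. Hence the transferred packet is automorphic. \qed

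\section{Proof of main theorems}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:qs}}
Formula \eqref{eq:qs} is Proposition~\ref{prop:qs}(2). For $q=1$ write $\boxplus$ for the transfer of a pair of packets.

We first prove functoriality for $G=Sp(2n)$. Let $\Pi_1$ and $\Pi_2$ be automorphic packets of the symplectic and orthogonal factors. If the parameter of $\Pi_1$ has no constituent of $GL$-type, apply (G4). Otherwise (G4) gives $\Pi_1=\Pi_o\boxplus\Pi_b$ with both factors automorphic, where $\Pi_b$ carries exactly the constituents of $GL$-type. At every place $\Pi_b$ is induced from general linear groups, so transfer with it is parabolic induction up to $\theta_0$. Hence
\[
\Pi_1\boxplus\Pi_2=\Pi_o\boxplus(\Pi_b\boxplus\Pi_2).
\]
The right side is automorphic by Proposition~\ref{prop:funct} and (G4).

Now let $q$ be arbitrary, and assume \eqref{eq:smf} for smaller groups. Then \eqref{eq:count} holds for all $s\ne1$. If $s$ is nontrivial at some finite place, Proposition~\ref{prop:qs}(3) gives functoriality. Otherwise each component $s_i$ has $\alpha(s_i)=1$, so the datum comes from endoscopic data of the $\lG_i$. A packet of $\prod\lG_i$ restricts to a stable section, hence to a packet of $\lG$, and automorphic packets restrict to automorphic packets. So functoriality follows from the case $q=1$.

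Thus $E_s=|\cS|^{-1}\sum_{\gamma\in\Gamma/\Gamma_\phi}\Theta_{\gamma\Pi,s}$ for $s\ne1$. By \eqref{eq:qs}, the trace on $L^2_{disc,\phi}$ is the sum of these expressions over all $s\in\cS$. Subtracting gives \eqref{eq:smf}. \qed

\medskip
Let $q=1$ from now on. By \eqref{eq:smf}, all members of $\cA(\phi_H)$ have the same weight in \eqref{eq:stf}. By \eqref{eq:count}, those transferring to a given $\Pi$ have total weight $n_\phi/|\cS|$. So for every inner form,
\begin{equation}\label{eq:trace}
\tr L^2_{disc,\phi}(\lG',\zeta)=\frac{n_\phi}{|\cS|}\sum_{\Pi\in\cA(\phi)}\sum_{s\in\cS}\Theta'_{\Pi,s}.
\end{equation}
For proper elliptic $H$ the map $\Gamma_{\phi_H}\to\Gamma_\phi$ is onto, locally and globally, because every constituent of $\phi$ occurs in an eigenspace of $s$. This has two consequences.
\begin{enumerate}
\item[(i)] Two local packets above $\phi_H$ with the same transfer to $\lG$ are equal or conjugate under $o$.
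\item[(ii)] If $n_\phi=1$, then all terms of the average defining $\Theta'_{\Pi,s}$ are equal.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:localinner}}
Let $F$ be $p$-adic and $\Tran\Pi_H=\Pi$. Write $d(\pi)$ and $a(\pi)$ for the coefficients of $\Theta_\pi$ in $\Tran'\Theta_\Pi$ and $\Tran'\Theta_{\Pi_H}$.

\emph{Step 1: positivity.} Suppose that $H$ is elliptic and $\Pi_H$ is discrete. Take a number field with places $u_1,\dots,u_5$ at which the global data localize to the given ones. Choose an auxiliary representation for $K=H$ whose packet at each $u_j$ is a twist of $\Pi_H$. The invariant of $\lG'$ is killed by $4$. So there is a global inner form equal to $\lG'$ at $u_1,\dots,u_4$ and quasisplit elsewhere.

Apply \eqref{eq:trace} to representations that are generic away from the $u_j$. By Lemma~\ref{lem:iso} one automorphic packet contributes, and (ii) applies. If $H=G$, we get $\epsilon\prod_{j=1}^4d(\pi_j)\ge0$ for all $\pi_1,\dots,\pi_4$, with a constant $\epsilon$ of modulus one. So the nonzero $d(\pi)$ have a common argument. If $H\ne G$, varying the component at $u_5$ gives
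\[
\epsilon\prod_{j=1}^4d(\pi_j)\pm\epsilon'\prod_{j=1}^4a(\pi_j)\ge0,\qquad|\epsilon|=|\epsilon'|=1.
\]
Taking the $\pi_j$ equal, we obtain $|a(\pi)|\le|d(\pi)|$. Parabolic induction and the Jacquet--Langlands correspondence for general linear groups extend both conclusions to all tempered $\Pi_H$. We normalize so that $d(\pi)\ge0$, and put $\Pi'=\{\pi:d(\pi)>0\}$.

\emph{Step 2: the partition.} Let $\Pi$ be discrete. Then $\Tran'\Theta_\Pi$ is elliptic and has nonnegative coefficients. An elliptic virtual character is orthogonal to every properly induced character, for the inner product $(\cdot,\cdot)$ in which irreducible characters are orthonormal. So $\Pi'$ consists of discrete series. By \eqref{eq:ell} and positivity, these sets $\Pi'$ are nonempty and disjoint.

In general $\Pi$ is induced from a discrete packet $\Pi_M$. Then $\Pi'$ consists of the constituents induced from $\Pi'_M$, and is empty if $M$ does not transfer. So all the $\Pi'$ are disjoint. They exhaust the tempered dual by \eqref{eq:dec} and Step 1.

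\emph{Step 3: norms.} Assume $\Pi'\ne\emptyset$. For $\sigma\in\Pi_M\cup\Pi'_M$, write $W_\sigma=W^0_\sigma\rtimes R_\sigma$ for its stabilizer in the Weyl group, as in \cite[\S2]{Art93}. Evaluation at the identity is stable and is compatible with transfer to inner forms \cite[\S3]{Kot88}. Comparing Plancherel formulas as in \cite[\S9]{Sha}, and using Step 2, we see that the $\mu$-functions of all these $\sigma$ are proportional. So $W^0=W^0_\sigma$ does not depend on $\sigma$.

By descent, $\Tran'\Theta_{\Pi_H}$ is induced from the transfer of a discrete packet to a Levi subgroup $L\supseteq M$. By Step 1 this transfer is a combination of Arthur's elliptic characters $\Theta^L(\sigma,r)$, with $\sigma\in\Pi'_M$ and $r\in R^L_\sigma$ regular. A regular $r$ exists only if $W^0$ contains no reflection of $L$. In that case no two general linear factors of $\sigma$ in the classical part of $L$ are isomorphic or dual. Hence $r=-1$ on $\mathfrak a_M^L$.

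By \cite[\S\S3, 6]{Art93}, the elliptic square norm of a nonzero $\Theta^L(\sigma,r)$ is $|\Cent(r,R^L_\sigma)|\,|\det(1-r)|$. Its induction, if nonzero, has square norm $|\Cent(r,R_\sigma)|$ for $(\cdot,\cdot)$. Nonconjugate data are orthogonal for both products. On the span of these characters we therefore have
\[
(\Ind\Theta,\Ind\Theta_1)=\frac{1}{2^{\dim\mathfrak a_M^L}\,|\Cent(r,W^0)|}\sum_{w\in W(L)}\la w\Theta,\Theta_1\ra_{ell},
\]
with the same constant for $\lG$ and $\lG'$.

Combine this with \eqref{eq:ell}. The square norm of $\Tran'\Theta_{\Pi_H}$ is a constant independent of the inner form, times the sum of a character over the finite group of automorphisms fixing the descended packet. For $\lG$ the square norm is $|\cS|$. So for $\lG'$ it is $0$ or $|\cS|$. In particular $\sum d(\pi)^2=|\cS|$. Since $|a(\pi)|\le d(\pi)$, either $a=0$ or $|a(\pi)|=d(\pi)$ for all $\pi$.

Finally, by Step 3 of Section~\ref{sec:theta}, the classes of descended data that transfer to $\Pi$ correspond to the elements of $\cS$. Their nonzero transfers to $\lG'$ are orthogonal by the formula above, and they span the characters of $\Pi'$ by \eqref{eq:dec}. Their coefficient matrix is thus $|\cS|^{1/2}$ times a unitary matrix. Its columns give $|\Pi'|\,d(\pi)^2=|\cS|$, so $d(\pi)$ is constant on $\Pi'$. \qed

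\subsection{Proof of Theorem~\ref{thm:inner}}
We may assume that the set $\Sigma$ of places where $\lG'$ is not quasisplit is nonempty. Use the Whittaker normalization outside $\Sigma$, and normalize the transfer factors at $\Sigma$ so that their product over all places is canonical.

The packets $\Pi_H$ in the average $\Theta'_{\Pi,s}$ form an orbit under a subgroup of $\Gamma_H$. By (i) and \eqref{eq:sign}, this subgroup acts on $\Tran'\Theta_{\Pi_H}$ through a sign character. So the average is zero or equals each of its terms. By Theorem~\ref{thm:localinner} we can write
\[
\Theta'_{\Pi,s}=d(\Pi)\sum_{\pi\in\Pi'}\la s,\pi\ra\Theta_\pi,
\]
where $\la s,\pi\ra$ has modulus one on $R(\Pi)$ and is zero elsewhere. Note that $1\in R(\Pi)$.

Let $s,t\in R(\Pi)$. We claim that $x\mapsto\la x,\pi\ra$ is positive definite on the group generated by $s$ and $t$. Granting this, it is a convex combination of characters with modulus one at $s$ and $t$. So $\la st,\pi\ra=\la s,\pi\ra\la t,\pi\ra$. Then $R(\Pi)$ is a subgroup, $\la\cdot,\pi\ra$ is a character, and \eqref{eq:trace} becomes \eqref{eq:main}.

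To prove the claim, represent $s$ and $t$ by subsums $A$ and $B$ of $\phi$ with even dimension and trivial determinant. Let $\phi_1,\dots,\phi_4$ be $A-B$, $B-A$, $A\cap B$ and the rest of $\phi$. Let $K$ be the product of the corresponding groups, where a parameter of odd dimension is first twisted by its determinant. Write $H_x$ for the endoscopic group of $x\in\{1,s,t,st\}$. At each place take families through the local components of automorphic packets for the $\phi_j$. We show that the endoscopic packets for $\phi$, and those for auxiliary parameters of $K$, lie in common families.

\emph{The case $\dim\phi_3$ even.} Then $\lK$ is an endoscopic group of each $\lH_x$ with $x\ne1$. By Theorem~\ref{thm:qs}, an automorphic packet of $\lK$ transfers to automorphic packets $\Pi_x$ of the $\lH_x$. Their transfers to $\lG$ are automorphic, hence conjugate under $\Gamma$. Apply Lemma~\ref{lem:prop} to the condition that the local transfers through two of the $\lH_x$ differ by $\gamma$. This condition is analytic, and hypothesis (a) is clear. Hypothesis (b) holds because transfer preserves unramified packets outside a fixed finite set.

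So we may modify each $\Pi_x$ by a fixed element of $\Gamma_{H_x}$ in such a way that all have the same transfer, for every member of every local family. By Lemma~\ref{lem:iso}, the same is then true globally for auxiliary representations, and (ii) applies to them. For $\phi$ itself, $x\mapsto\Theta'_{\Pi,x}$ is an average of systems obtained by translating all the $\Pi_x$ by lifts of one element of $\Gamma$. It is enough to treat each such system.

\emph{The case $\dim\phi_3$ odd.} Then $t$ induces $o$ on $H_s$, so $o$ fixes the local packets of $\lH_s$ at every place, by (L1). Since $s\in R(\Pi)$, \eqref{eq:sign} shows that $\lG'$ is nowhere quaternionic. In particular $G$ is orthogonal. By (i), the local transfers now depend only on $x$ and the local packet of $\lG$. Also $\theta_0$ acts on these packets as a twist, by (L1). So the automorphic packets of any auxiliary parameter lie at $\Sigma$, up to twist, in the families through $\Pi$.

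In both cases, descent writes the local transfer at $v\in\Sigma$ along the family as
\[
\sum_\rho b_{x,v}(\rho)\,\Theta_{\Ind(\rho\otimes\nu)},
\]
where $\rho$ runs over a tempered packet of a Levi subgroup, and $b_{x,v}(\rho)$ does not depend on $\nu$.

Take an auxiliary parameter $\dot\phi$ with $U=\Sigma$. By Lemma~\ref{lem:glob} we can choose it so that the $\Ind(\rho\otimes\nu)$ are irreducible and distinct. We can also require that, at some $w\in S_0$, its constituents are linearly independent modulo $2$ as sums of irreducible parameters. For this, give each constituent of dimension greater than one a two-dimensional summand that the others do not have. If two constituents are characters, take $w$ where they differ.

Then the group $\cS$ of $\dot\phi$ injects into the local group at $w$. Varying the component at $w$ in \eqref{eq:trace} expresses every Fourier coefficient of the global pairing as a positive multiple of a multiplicity. Hence
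\[
x\longmapsto\prod_{v\in\Sigma}b_{x,v}(\rho_v)
\]
is positive definite for all $(\rho_v)$. At the value of $\nu$ belonging to $\phi$, each $\Ind(\rho\otimes\nu)$ is a sum of members of $\Pi'_v$. So the coefficient of $\pi$ is a nonnegative combination of these functions. This proves the claim, and with it Theorems~\ref{thm:inner} and~\ref{thm:A}. \qed

\end{document}
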